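\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\def\Ak{{\mathcal A}}
\def\Bk{{\mathcal B}}
\def\Dk{{\mathcal D}}
\def\Gk{{\mathcal G}}
\def\Kk{{\mathcal K}}
\def\Lk{{\mathcal L}}
\def\Uk{{\mathcal U}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Normal Expansions for Bases in a Cantor Set]{Normal Expansions for Bases in a Cantor Set and Equidistribution without the Pisot Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
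We prove that the $\beta$-expansion of $1$ is normal for almost every base $\beta$ with respect to any non-atomic self-similar measure, and that the same holds for the critical orbit of the tent map. Both statements follow from an equidistribution theorem for maps of constant slope. It also extends the normality theorems of Cassels--Schmidt, Host, and Hochman--Shmerkin from Pisot bases to arbitrary real bases.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Typical Parameters for Expanding Interval Maps}

Expansions of real numbers in a base $\beta>1$ are generated by the map $T_\beta(y)=\beta y \bmod 1$. R\'enyi \cite{Re} and Parry \cite{Pa} showed that this map has a unique absolutely continuous invariant probability measure $m_\beta$. A number is called \emph{normal in base $\beta$} if its orbit is equidistributed with respect to $m_\beta$. One orbit plays a special role: the orbit of $1$ determines which digit sequences can occur, and it also determines the density of $m_\beta$. In the family of tent maps $y\mapsto 1-\beta|y|$, the same role is played by the orbit of the turning point.

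The ergodic theorem says nothing about an individual orbit, but one can let the parameter vary instead. Schmeling \cite{Sch} proved that $1$ is normal in base $\beta$ for Lebesgue almost every $\beta$. For Lebesgue almost every tent map, the critical orbit was shown to be dense in the core by Brucks and Misiurewicz \cite{BM} and to be equidistributed by Bruin \cite{Br}. Such results are now available for many piecewise expanding families \cite{FP, Sn} and for the quadratic family \cite{AM}. The exceptional sets are large, however. For instance, the bases for which the orbit of $1$ is not even dense have full Hausdorff dimension \cite{Sch}.

What happens when the parameter is confined to a fractal set? Let $C$ be the middle-thirds Cantor set. Is the expansion of $1$ normal for almost every $\beta\in 1+C$, with respect to the Cantor measure? Since the exceptional set has dimension one, a comparison of dimensions cannot decide this. The proofs mentioned above do not apply either, because they rest on the fact that Lebesgue measure on the parameters is carried to an absolutely continuous measure on the phase space. For the simpler sequence $\beta^n \bmod 1$ the corresponding question has been treated by estimating exponential sums \cite{Ba, ACWW}. The point $T_\beta^n(1)$, on the other hand, is a polynomial in $\beta$ whose coefficients themselves depend on $\beta$.

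We will show that the answer is yes. In fact, the Cantor measure may be replaced by any non-atomic self-similar measure, with arbitrary overlaps, or more generally by any ergodic measure of positive dimension on a self-similar set (Theorem~\ref{t.one}). The same is true for the tent family (Theorem~\ref{t.tent}).

\subsection{Normal Numbers in Fractal Sets}

The question above is the parameter version of a classical one, in which the base is fixed and the point is chosen from a fractal. Cassels \cite{Ca} and Schmidt \cite{Sc} proved that almost every point of $C$ is normal in base $2$. Host \cite{Ho} proved that almost every point for an ergodic $\times b$-invariant measure of positive entropy is normal in every integer base coprime to $b$, and the coprimality assumption was weakened by Lindenstrauss \cite{Li}. Hochman and Shmerkin \cite{HS} obtained these theorems, and analogous ones for self-similar measures with separation, under multiplicative independence alone and for all Pisot bases. The separation condition was removed in \cite{ABS}; see also \cite{BKPW}.

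The Pisot assumption is used in an essential way in \cite{HS}. One has to find, for a $T_\beta$-invariant measure of non-maximal entropy, a second measure whose convolution with it has abnormally small dimension. The construction of this measure relies on the arithmetic of $\beta$. To our knowledge, the case of a general real base has remained open. It cannot be avoided in the parameter problem, where almost every base is transcendental. We remove the Pisot assumption in Theorem~\ref{t.fixed}. For example, almost every point of $C$ is normal in the bases $3/2$ and $e$.

Our argument uses no convolutions and no arithmetic. After $n$ iterations, a small piece of the fractal has been stretched to a copy of the whole fractal, scaled by some factor $t$. Two points $y,y'$ of this copy, with positions $k,k'$ in the fractal, satisfy $|y'-y|=t|k'-k|$. As $n$ varies, $\log t$ becomes equidistributed. It evolves by translations, and for this reason a long block of digits of $y$ and $k$ reveals very little about it. If $k'$ is chosen afresh, then $t$ is still almost unknown given $y,k,k'$, and so $y'$ has almost maximal entropy. But $y'$ and $y$ have the same law. Hence every limit distribution has maximal entropy.

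Several of these ingredients have predecessors. Identifying a limit distribution through its entropy is the strategy of \cite{HS}. The fact that the rotation of scales carries no entropy is central to the proofs by Wu \cite{Wu} and Austin \cite{Au} of Furstenberg's intersection conjecture, which was proved independently by Shmerkin \cite{Sh}. Fixing $(y,k)$ and letting $t$ vary is an entropy version of the ``bush'' argument for Kakeya sets \cite{Bo}.

\subsection{Structure of the Paper}

Section~\ref{s.crit} contains two general entropy inequalities. In Section~\ref{s.main} we use them to prove an equidistribution theorem for maps of constant slope, in which both the slope and the initial point may depend on a point of the fractal. The results announced above are derived from it in Section~\ref{s.appl}. Section~\ref{s.open} lists some problems that we do not solve, and an appendix collects the facts about self-similar measures that are needed to check our hypotheses.

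\section{A Criterion for Large Entropy}\label{s.crit}

All random variables in this section take finitely many values. We write $H$ for Shannon entropy and $I$ for mutual information, and we use natural logarithms.

Let $F,\zeta,Z,W$ be random variables, where $\zeta$ takes at most $Q$ values, and let $U$ be a function of $Z$ with values in a finite set $\Uk$. Let $(\zeta',Z',U',W')$ be a copy of $(\zeta,Z,U,W)$ that is conditionally independent of it given $F$. Let $\lambda$ be a probability measure on $\Uk$ with $\lambda(U)>0$ almost surely, and put
\[
\Delta=\E\big[-\log\lambda(U)\big]-H(U\mid F).
\]
Thus $\Delta$ is the average relative entropy, with respect to $\lambda$, of the law of $U$ given $F$.

\begin{prop}\label{p.crit}
Let $\Bk\subset\Uk\times\Uk$, $b>0$, $R\ge1$, and set
\[
\Gk=\big\{u\in\Uk:\ \lambda\{u':(u,u')\in\Bk\}\le e^{-b}\big\}.
\]
Suppose that each value of $(Z,U',W')$ with $(U,U')\notin\Bk$ is compatible with at most $R$ values of $\zeta$. Then
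\[
H(W)\ \ge\ H(\zeta\mid Z)-\Delta-\log R-\Big(\PP(U\notin\Gk)+\frac{\Delta+\log2}{b}\Big)\log Q .
\]
\end{prop}

\begin{proof}
We have $H(U')\le\E[-\log\lambda(U')]$, so $I(U';F)\le\Delta$. Since $U'$ is independent of $(\zeta,Z)$ given $F$, it follows that $I(U';\zeta,Z)\le\Delta$. Hence
\begin{equation}\label{e.c1}
H(\zeta\mid Z,U')\ge H(\zeta\mid Z)-\Delta .
\end{equation}

Let $P_1$ be the law of $(F,U,U')$, and let $P_2$ be the product of the law of $(F,U)$ with $\lambda$. The relative entropy of $P_1$ with respect to $P_2$ equals $\Delta$. Passing to the partition generated by an event $E$ can only decrease it, so $P_1(E)\log(1/P_2(E))\le\Delta+\log2$. The event $E=\{U\in\Gk,\ (U,U')\in\Bk\}$ has $P_2(E)\le e^{-b}$. Therefore
\[
p:=\PP\big((U,U')\in\Bk\big)\le\PP(U\notin\Gk)+\frac{\Delta+\log2}{b}.
\]
By assumption, $H(\zeta\mid Z,U',W')\le\log R+p\log Q$. Finally,
\[
H(W)=H(W')\ge H(\zeta\mid Z,U')-H(\zeta\mid Z,U',W'),
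\]
and the claim follows from \eqref{e.c1}.
\end{proof}

In our application $\zeta$ is a fine discretization of the scaling factor. The following lemma will show that $H(\zeta\mid Z)$ is close to $H(\zeta)$.

\begin{lemma}\label{l.info}
Let $(Z_j,\zeta_j)_{j\ge0}$ be a stationary process such that
\[
H(\zeta_j\mid\zeta_0,Z_0,\dots,Z_{j-1})\le\log2\qquad\text{for all }j\ge1.
\]
Let $h_Z$ be the entropy rate of $(Z_j)$. Then for every $L\ge1$,
\[
I(\zeta_0;Z_0,\dots,Z_{L-1})\le H(Z_0,\dots,Z_{L-1})-Lh_Z+\log2 .
\]
\end{lemma}

\begin{proof}
Put $V_i=(Z_{iL},\dots,Z_{iL+L-1})$. By the assumption and stationarity,
\[
H(V_i\mid\zeta_0,V_0,\dots,V_{i-1})\le H(V_i\mid\zeta_{iL})+\log2=H(V_0\mid\zeta_0)+\log 2.
\]
Thus $qLh_Z\le H(V_0,\dots,V_{q-1})\le H(\zeta_0)+q\big(H(V_0\mid\zeta_0)+\log2\big)$. Divide by $q$ and let $q\to\infty$.
\end{proof}

\begin{remark}
The upper bound in Lemma~\ref{l.info} is $o(L)$ and does not involve $\zeta$. We may therefore let the discretization become exponentially fine as $L$ grows.
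\end{remark}

\section{Equidistribution for Maps of Constant Slope}\label{s.main}

The following objects are {\it fixed throughout this section}. Let $f_i(x)=r_ix+b_i$, $i\in\Ak$, be finitely many maps of $\R$ with $0<|r_i|<1$. No separation is assumed. Let $\pi(\om)=\lim_n f_{\om_1}\circ\dots\circ f_{\om_n}(0)$ be the coding map on $\Ak^\N$, and let $\sigma$ be the shift. Put
\[
S_j(\om)=-\log|r_{\om_1}\cdots r_{\om_j}| .
\]
If $\om$ and $\om'$ have the same first $j$ symbols, then
\begin{equation}\label{e.scale}
|\pi\om'-\pi\om|=e^{-S_j(\om)}\,|\pi\sigma^j\om'-\pi\sigma^j\om| .
\end{equation}
Let $\mu$ be an ergodic $\sigma$-invariant probability measure with entropy $h$, and let $\chi=\int S_1\,d\mu$. We assume that the image measure $\pi\mu$ has \emph{positive dimension}: for some $D>0$,
\begin{equation}\label{e.dim}
\liminf_{r\to0}\frac{\log\pi\mu([x-r,x+r])}{\log r}\ge D\qquad\text{for $\pi\mu$-a.e. }x .
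\end{equation}
Write $\ee(x)=e^{2\pi ix}$. We call $\beta>1$ \emph{non-resonant} if
\begin{equation}\label{e.nonres}
\lim_{n\to\infty}\int\Big|\frac1n\sum_{k=0}^{n-1}\ee\Big(\frac{qS_k}{\log\beta}\Big)\Big|\,d\mu=0\qquad\text{for all }q\in\Z\setminus\{0\}.
\end{equation}
All but countably many $\beta$ are non-resonant; see Proposition~\ref{p.res}.

We let $T_\beta:J\to J$ denote one of the following two families.
\begin{itemize}
\item The \emph{$\beta$-transformation}: $\beta>1$, $J=[0,1]$, and $T_\beta y=\beta y-\lfloor\beta y\rfloor$. The digit of $y$ is $a=\lfloor\beta y\rfloor$, and we put $\tau(a)=1$.
\item The \emph{tent map}: $1<\beta\le2$, $J=[-1,1]$, and $T_\beta y=1-\beta|y|$. The digit of $y$ is $a=1$ if $y\ge0$ and $a=-1$ otherwise, and we put $\tau(a)=-a$.
\end{itemize}
In both cases $T_\beta y=\tau(a)(\beta y-a)$. The \emph{itinerary} of $y$ is the sequence $a_1a_2\ldots$ of the digits of $y,T_\beta y,\dots$. With $\tau_i=\tau(a_1)\cdots\tau(a_i)$ and $\tau_0=1$ we have
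\begin{equation}\label{e.exp}
y=\sum_{i=1}^n\tau_{i-1}a_i\beta^{-i}+\tau_n\beta^{-n}T_\beta^ny .
\end{equation}
In particular, $y=Y_\beta(a):=\sum_{i\ge1}\tau_{i-1}a_i\beta^{-i}$.

We need two classical facts. The map $T_\beta$ has a unique absolutely continuous invariant probability measure $m_\beta$, which is the Ces\`aro limit of the images of normalized Lebesgue measure \cite{Re, LY}. Moreover, $m_\beta$ is the only invariant probability measure of entropy $\log\beta$ \cite{H1, H2}. Note that $\beta\mapsto\int\varphi\,dm_\beta$ is a Borel function for every continuous $\varphi$.

\begin{theorem}\label{t.main}
Let $\Omega\subset\Ak^\N$ be a Borel set, let $\Kk$ be a compact set of non-resonant slopes, and let
\[
\beta:\Omega\to\Kk,\qquad X:\Omega\to J,\qquad c:\Omega\to[C_0^{-1},C_0]
\]
be Borel functions. Put $y_n(\om)=T_{\beta(\om)}^nX(\om)$, and let $a(\om)$ be the itinerary of $X(\om)$ under $T_{\beta(\om)}$. Suppose the following.
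\begin{enumerate}
\item[(i)] For all $\beta_*\in\Kk$ and $\ell\ge1$ there is $\eps>0$ with this property: as $y$ ranges over a subset of $J$ of diameter at most $\eps$, and $\beta$ over $\Kk\cap[\beta_*-\eps,\beta_*+\eps]$, the first $\ell$ digits of $y$ under $T_\beta$ form at most two different words.
\item[(ii)] For every $C>0$,
\[
|y_n(\om')-y_n(\om)|-c(\om)\beta(\om)^n|\pi\om'-\pi\om|\to0\qquad(n\to\infty),
\]
uniformly over the pairs $\om,\om'\in\Omega$ for which $a(\om)$ and $a(\om')$ have the same first $n$ digits and $|\pi\om'-\pi\om|\le C\beta(\om)^{-n}$.
\end{enumerate}
Then for $\mu$-almost every $\om\in\Omega$, the sequence $(y_n(\om))_{n\ge0}$ is equidistributed with respect to $m_{\beta(\om)}$.
\end{theorem}

The rest of the section is devoted to the proof, which is by contradiction. We first set up the notation and then prove four lemmas.

If the conclusion fails, there are $\varphi\in C(J)$, $\eta>0$, and a set $\Omega_0\subset\Omega$ of positive measure on which
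\begin{equation}\label{e.bad}
\Big|\frac1N\sum_{n=0}^{N-1}\varphi(y_n(\om))-\int\varphi\,dm_{\beta(\om)}\Big|>\eta
\end{equation}
for infinitely many $N$. By Lusin's theorem we may shrink $\Kk$ and $\Omega_0$ so that $\beta\mapsto\int\varphi\,dm_\beta$ is continuous on $\Kk$. By the theorems of Birkhoff, Shannon--McMillan--Breiman, and Egorov, we may also assume that, uniformly on $\Omega_0$ as $M\to\infty$,
\begin{equation}\label{e.unif}
\frac1M\sum_{j=0}^{M-1}\delta_{\sigma^j\om}\to\mu,\qquad-\frac1M\log\mu[\om_1\dots\om_M]\to h .
\end{equation}
Here $[u]$ is the cylinder determined by the word $u$.

By the Borel--Cantelli lemma, there are infinitely many $N$ for which \eqref{e.bad} holds on a subset of $\Omega_0$ of measure at least $N^{-2}$. The pigeonhole principle then gives, for infinitely many $N$, a set $B_N\subset\Omega_0$ and numbers $\beta_N\in\Kk$ and $c_N$ such that
\begin{equation}\label{e.BN}
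\mu(B_N)\ge N^{-6},\qquad|\beta(\om)-\beta_N|\le N^{-2},\qquad|c(\om)-c_N|\le N^{-1}\quad(\om\in B_N),
\end{equation}
and such that \eqref{e.bad} holds on $B_N$ with the difference having constant sign. Passing to a subsequence, we assume that $\beta_N\to\beta_*\in\Kk$ and $c_N\to c_*>0$.

Put $M=\lfloor N\log\beta_N/\chi\rfloor$ and $M_0=\lceil\sqrt M\rceil$. Choose $\om$ according to $\mu$ conditioned on $B_N$. Independently, choose $m$ uniformly in $\{M_0,\dots,M\}$. Write $a_i$ for the digits of $a(\om)$, and define
\[
n(j)=\Big\lfloor\frac{S_j(\om)}{\log\beta_N}\Big\rfloor,\qquad s_j=\frac{S_j(\om)}{\log\beta_N}-n(j)\in[0,1).
\]
Thus $n(j)$ is the time needed to stretch a cylinder of level $j$ to roughly unit size. There is a constant $C_1\in\N$ with $0\le n(j+1)-n(j)\le C_1$. By \eqref{e.unif}, we have $n(M)=N+o(N)$ uniformly on $B_N$. Define further
\[
P_j=\big(\om_1\dots\om_j,\ a_1\dots a_{n(j)}\big),\qquad
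Z_j=\big(\om_{j+1},\ a_{n(j)+1}\dots a_{n(j+1)}\big),\qquad F=(m,P_m),
\]
and
\[
U_L=\om_{m+1}\dots\om_{m+L},\qquad W_L=a_{n(m)+1}\dots a_{n(m)+L}.
\]
The digits lie in a fixed finite set $\Dk$, so the $Z_j$ take values in a fixed finite set as well.

We will always let $N\to\infty$ first and $L\to\infty$ afterwards. The symbol $o(1)$ refers to the first limit, with $L$ fixed, and $o(L)$ refers to the second. Constants $C$ depend on neither $N$ nor $L$. By a diagonal argument we may assume that the laws, and the bounded entropies, that appear below converge as $N\to\infty$. In particular, by \eqref{e.unif}, the law of $U_L$ converges to the law of $\om_1\dots\om_L$ under $\mu$.

Suppose that $M_0\le j\le M$, and that $\om,\om'\in B_N$ have the same value of $P_j$. Since $n(j)\le CN$, we have $\beta(\om)^{n(j)}=(1+o(1))\beta_N^{n(j)}$ by \eqref{e.BN}. Hence assumption (ii) and \eqref{e.scale} give the basic relation
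\begin{equation}\label{e.lin}
|y_{n(j)}(\om')-y_{n(j)}(\om)|=c_*\beta_*^{-s_j}\,|\pi\sigma^j\om'-\pi\sigma^j\om|+o(1),
\end{equation}
uniformly in $j,\om,\om'$.

\begin{lemma}\label{l.count}
There is a non-decreasing function $\psi(L)=o(L)$ such that the following holds for every $L$ and all large $N$. As $y$ ranges over a subset of $J$ of diameter at most $\beta_*^{-L}$, and $\beta$ over $\beta(B_N)$, the first $L$ digits of $y$ under $T_\beta$ form at most $e^{\psi(L)}$ words.
\end{lemma}

\begin{proof}
Fix $\ell$, take $\eps$ from (i), and choose $j_\ell\in\N$ with $\beta_*^{-j_\ell}<\eps/2$. Suppose two of the pairs $(y,\beta)$ have the same first $j$ digits, where $j\le L-j_\ell$. By \eqref{e.exp}, their $j$-th iterates differ by at most $\beta_*^{j-L}+o(1)<\eps$. So each word of length $j$ has at most two continuations by $\ell$ further digits. The number of words of length $L$ is therefore at most $2^{L/\ell+1}|\Dk|^{j_\ell}$. Let $\psi(L)$ be one plus the infimum over $\ell$ of the logarithm of this bound.
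\end{proof}

In particular, for large $N$,
\begin{equation}\label{e.words}
\#\{\text{words of length $L$ occurring in some }a(\om),\ \om\in B_N\}\le C\beta_*^Le^{\psi(L)}.
\end{equation}

The next lemma says that conditioning on $B_N$ and on the past digits hardly affects the future symbols of $\om$.

\begin{lemma}\label{l.fresh}
We have $\lim_N\big(\E[-\log\mu[U_L]]-H(U_L\mid F)\big)=o(L)$.
\end{lemma}

\begin{proof}
The quantity in question is non-negative, and its first term converges to $Lh+o(L)$. So it suffices to show that $\lim_NH(U_L\mid F)\ge Lh-o(L)$.

Let $H_j=H(P_j)$. This is non-decreasing in $j$, and $H_j\le Cj$. By \eqref{e.unif} and \eqref{e.BN}, every value of $\om_1\dots\om_M$ has probability at most $N^6e^{-Mh+o(M)}$. Hence $H_M\ge Mh-o(M)$. Telescoping, we get
\begin{equation}\label{e.tel}
\frac1{M-M_0+1}\sum_{j=M_0}^M(H_{j+L}-H_j)\ge\frac{L(H_M-H_{M_0+L})}{M-M_0+1}\ge Lh-o(1).
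\end{equation}

Now fix $j$ in this range, and fix the values of $P_j$ and $\om_{j+1}\dots\om_{j+L}$. Then $L'=n(j+L)-n(j)\le C_1L$ is determined, and $\pi\sigma^j\om$ lies in a set of diameter at most $C\beta_*^{-L'}$. By \eqref{e.lin}, the same is true of $y_{n(j)}(\om)$ when $N$ is large. By Lemma~\ref{l.count}, $P_{j+L}$ takes at most $Ce^{\psi(C_1L)}$ values. Thus
\[
H_{j+L}-H_j\le H(\om_{j+1}\dots\om_{j+L}\mid P_j)+\psi(C_1L)+C .
\]
Average over $j$ and use \eqref{e.tel}.
\end{proof}

Fix $\kappa\in\N$ with $\max_i|r_i|^\kappa\le\beta_*^{-2}$. Then $n(j+\kappa L)-n(j)\ge L$ for large $N$. For a given $L$, put
\[
\zeta_j=\lfloor\beta_*^Ls_j\rfloor,\qquad\zeta=\zeta_m,\qquad Z=(Z_m,\dots,Z_{m+\kappa L-1}).
\]
Note that $Z$ determines both $U_{\kappa L}$ and $W_L$.

\begin{lemma}\label{l.phase}
We have $\lim_NH(\zeta\mid Z)\ge L\log\beta_*-o(L)$.
\end{lemma}

\begin{proof}
Modulo $1$ we have $s_{m+k}=s_m+S_k(\sigma^m\om)/\log\beta_N$. For fixed $k$, the total variation distance between the laws of $m$ and $m+k$ is $o(1)$. So for all $q\ne0$ and $n\ge1$,
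\[
|\E\,\ee(qs_m)|\le\E\,\Big|\frac1n\sum_{k=0}^{n-1}\ee\Big(\frac{qS_k(\sigma^m\om)}{\log\beta_N}\Big)\Big|+o(1).
\]
As $N\to\infty$, the right-hand side converges to the integral in \eqref{e.nonres} with $\beta=\beta_*$. Since $\beta_*$ is non-resonant, the law of $s_m$ converges to Lebesgue measure. Hence $\lim_NH(\zeta)\ge L\log\beta_*-C$.

The law of $(Z_{m+j},\zeta_{m+j})_{j\ge0}$ converges to that of a stationary process, whose first component does not depend on $L$. The difference $s_{m+j}-s_m$ is determined by $Z_m,\dots,Z_{m+j-1}$. So, given these variables and $\zeta_m$, the variable $\zeta_{m+j}$ takes at most two values. The limit process therefore satisfies the assumption of Lemma~\ref{l.info}. Applying that lemma with blocks of length $\kappa L$ gives $\lim_NI(\zeta;Z)=o(L)$.
\end{proof}

\begin{lemma}\label{l.max}
We have $\lim_NH(W_L)\ge L\log\beta_*-o(L)$.
\end{lemma}

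\begin{proof}
Fix $0<\eps<1$. We apply Proposition~\ref{p.crit} with $F,\zeta,Z$ as above, with $U=U_{\kappa L}$, $W=W_L$, $Q=\lceil\beta_*^L\rceil$, and with $\lambda(u)=\mu[u]$. The primed variables are computed from a copy $\om'$ of $\om$ that is conditionally independent of $\om$ given $F$. Put
\[
k=\pi\sigma^m\om,\quad k'=\pi\sigma^m\om',\quad y=y_{n(m)}(\om),\quad y'=y_{n(m)}(\om').
\]
The sequences $\om$ and $\om'$ share the values of $m$ and $P_m$, and hence of $n(m)$ and $s_m$. By \eqref{e.lin},
\begin{equation}\label{e.bush}
|y'-y|=c_*\beta_*^{-s_m}|k'-k|+o(1).
\end{equation}

For each word $u$ of length $\kappa L$, choose a point $\hat k(u)\in\pi[u]$. The set $\pi[u]$ has diameter at most $C\beta_*^{-2L}$. Let
\[
\Bk=\big\{(u,u'):|\hat k(u)-\hat k(u')|\le\beta_*^{-\eps L}\big\},\qquad b=\tfrac12D\eps L\log\beta_* .
\]
For large $L$ and any $x\in\pi[u]$, the $\lambda$-measure of $\{u':(u,u')\in\Bk\}$ is at most the $\pi\mu$-measure of the interval of radius $2\beta_*^{-\eps L}$ around $x$. By \eqref{e.dim}, it follows that $\lambda(\Gk)\to1$ as $L\to\infty$. Recall that the law of $U$ converges to $\lambda$ as $N\to\infty$.

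Now fix a value of $(Z,U',W')$ with $(U,U')\notin\Bk$. It determines $k$ and $k'$ up to an error $C\beta_*^{-2L}$, and $|k'-k|\ge\frac12\beta_*^{-\eps L}$ if $L$ is large. By \eqref{e.exp}, it determines $y$ and $y'$ up to an error $C\beta_*^{-L}+o(1)$. For large $N$, it therefore determines $s_m$ up to an error $C\beta_*^{-(1-\eps)L}$, by \eqref{e.bush}. So we may take $R=C\beta_*^{\eps L}$.

By Lemma~\ref{l.fresh}, $\lim_N\Delta=o(L)$. Proposition~\ref{p.crit} and Lemma~\ref{l.phase} now give
\[
\lim_NH(W_L)\ge(1-\eps)L\log\beta_*-o(L).
\]
Since $\eps$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $\rho$ be the limit of the law of $\sigma^na(\om)$, where $n$ is uniform in $\{0,\dots,N-1\}$ and independent of $\om$. It is a shift-invariant measure on $\Dk^\N$. By \eqref{e.words}, every invariant measure on its support has entropy at most $\log\beta_*$.

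We claim that $h(\rho)=\log\beta_*$. Suppose instead that $h(\rho)<\log\beta_*-2\eta_1$ with $\eta_1>0$. Let $V_L$ be the set of words $w$ of length $L$ with $\rho[w]\ge\beta_*^{-L}e^{\eta_1L}$. Then $|V_L|\le\beta_*^Le^{-\eta_1L}$. The entropy of $\rho$ on words of length $L$ is at least $(1-\rho(V_L))L(\log\beta_*-\eta_1)$. Hence $\rho(V_L)\ge\eta_2$ for some $\eta_2>0$ and all large $L$.

Let $V_L^+$ consist of the words of length $L+C_1$ in which a word of $V_L$ begins at one of the first $C_1$ places. Then $|V_L^+|\le C|V_L|$. All but $o(N)$ of the times $n<N$ satisfy $n(j)\le n<n(j+1)$ for some $j\in\{M_0,\dots,M\}$, and each $j$ accounts for at most $C_1$ of them. Since $M\le CN$, we obtain
\[
\lim_N\PP(W_{L+C_1}\in V_L^+)\ge\eta_3
\]
for some $\eta_3>0$ and all large $L$. Together with \eqref{e.words}, this yields
\[
\lim_NH(W_{L+C_1})\le L\log\beta_*-\eta_1\eta_3L+o(L),
\]
contrary to Lemma~\ref{l.max}. The claim is proved. Since entropy is affine and atoms of $\rho$ would be periodic, it also follows that $\rho$ has no atoms.

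Every initial word of a sequence $a\in\operatorname{supp}\rho$ occurs, for all large $N$, in the itinerary of a point of $B_N$. This has two consequences. First, by (i), the map $Y=Y_{\beta_*}$ is at most two-to-one on $\operatorname{supp}\rho$. Second, $a_1$ is the digit of $Y(a)$ for $T_{\beta_*}$, and $Y(\sigma a)=T_{\beta_*}Y(a)$, unless $Y(a)$ is one of the finitely many endpoints of the intervals on which the digit is constant. The exceptional sequences form a finite set, which has $\rho$-measure zero. Thus $Y\rho$ is $T_{\beta_*}$-invariant, and $Y$ is an isomorphism whose inverse is given by the itinerary. So $Y\rho$ has entropy $\log\beta_*$, and consequently $Y\rho=m_{\beta_*}$.

On $B_N$ we have $y_n(\om)=Y_{\beta(\om)}(\sigma^na(\om))=Y(\sigma^na(\om))+o(1)$ uniformly. Hence
\[
\E\Big[\frac1N\sum_{n=0}^{N-1}\varphi(y_n(\om))\Big]\to\int\varphi\circ Y\,d\rho=\int\varphi\,dm_{\beta_*}.
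\]
Also $\int\varphi\,dm_{\beta(\om)}\to\int\varphi\,dm_{\beta_*}$ uniformly on $B_N$. This is impossible, because \eqref{e.bad} holds on $B_N$ with constant sign.
\end{proof}

\section{The Expansion of One, the Tent Family, and Arbitrary Bases}\label{s.appl}

In this section $\pi$ and $\mu$ are as in Section~\ref{s.main}, so that \eqref{e.dim} holds. We let $g:\R\to\R$ be a $C^1$ function whose derivative does not vanish, and we put
\[
\nu=(g\circ\pi)\mu .
\]
By Proposition~\ref{p.dim}, these measures include all non-atomic self-similar measures, all ergodic $\times b$-invariant measures of positive entropy, and the images of such measures under $C^1$ diffeomorphisms.

\begin{theorem}\label{t.one}
Suppose that $\nu((1,\infty))=1$, and let $x\in(0,1]$. Then $x$ is normal in base $\beta$ for $\nu$-almost every $\beta$. In particular, this holds for $x=1$.
\end{theorem}

\begin{theorem}\label{t.tent}
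Suppose that $\nu((1,2])=1$. Then for $\nu$-almost every $\beta$, the orbit of the turning point of the tent map $y\mapsto1-\beta|y|$ is equidistributed with respect to the absolutely continuous invariant probability measure.
\end{theorem}

\begin{remark}
Lebesgue measure on an interval is self-similar, so these statements contain the equidistribution theorems of Schmeling \cite{Sch} and Bruin \cite{Br}. No condition on the contraction ratios is needed, since the resonant slopes form a $\nu$-null set.
\end{remark}

\begin{proof}[Proof of Theorems~\ref{t.one} and~\ref{t.tent}]
Put $\beta(\om)=g(\pi\om)$. Let $X$ be the constant $x$ in the first theorem, and the critical value $1$ in the second. By \eqref{e.dim}, $\nu$ has no atoms. The slopes that are algebraic or resonant form a countable set. So it suffices to treat a compact set $\Kk$ of transcendental non-resonant slopes. We check the assumptions of Theorem~\ref{t.main}.

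\smallskip
\emph{Assumption (i).} Define generalized itineraries by allowing both choices at the endpoints of the branches. For the $\beta$-transformation, this means that any integer digit $a\ge0$ with $\beta y-a\in[0,1]$ is allowed. For the tent map, both digits are allowed at $y=0$. In both cases the next point is $\tau(a)(\beta y-a)$.

After a choice has been made, the orbit is at $1$, or at the fixed point $0$ of the $\beta$-transformation. No further choice arises from that fixed point. Nor does one arise from $1$ if the slope $\beta_*$ is transcendental, because the $j$-th iterate of $1$ is an integer polynomial in $\beta_*$ of degree $j$. So every $y\in J$ has at most two generalized itineraries for $\beta_*$. The set of pairs $(y,\beta)$ that admit a given generalized itinerary of length $\ell$ is closed. Thus (i) follows by compactness.

\smallskip
\emph{Assumption (ii).} Let $a$ be the itinerary of $X$ under $T_\beta$, and define
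\[
G_n(z)=X-\sum_{i=1}^n\tau_{i-1}a_iz^{-i},\qquad\gamma(\beta)=\sum_{i\ge1}i\,\tau_{i-1}a_i\beta^{-i-1}.
\]
Then $G_n'(\beta)\to\gamma(\beta)$ uniformly on $\Kk$, and $G_n''$ is uniformly bounded on the convex hull of $\Kk$. Suppose that $\beta'\in\Kk$ gives the same first $n$ digits and that $|\beta'-\beta|\le C\beta^{-n}$. By \eqref{e.exp}, $T_z^nX=\tau_nz^nG_n(z)$ for $z=\beta,\beta'$. Since $(\beta'/\beta)^n\to1$, we get, with errors tending to zero uniformly as $n\to\infty$,
\[
|T_{\beta'}^nX-T_\beta^nX|=\beta^n|G_n(\beta')-G_n(\beta)|+o(1)=|\gamma(\beta)|\,\beta^n|\beta'-\beta|+o(1).
\]
As $g'$ is uniformly continuous on compact sets, (ii) holds with
\[
c(\om)=|\gamma(\beta(\om))\,g'(\pi\om)| .
\]
It remains to show that $\gamma$ does not vanish on $\Kk$. We can then apply Theorem~\ref{t.main} to the sets $\Omega=\{\om:\beta(\om)\in\Kk,\ C_0^{-1}\le c(\om)\le C_0\}$ and let $C_0\to\infty$.

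\smallskip
\emph{Non-vanishing of $\gamma$.} Write $y_j=T_\beta^jX$ and $D_j=\tau_j\beta^j$. Then $y_j/D_j=\sum_{i>j}\tau_{i-1}a_i\beta^{-i}$, and summing over $j$ gives
\[
\beta\gamma(\beta)=\sum_{j\ge0}\frac{y_j}{D_j}.
\]
For the $\beta$-transformation all terms are non-negative and the first is $x>0$.

For the tent map the non-vanishing is the well-known transversality of this family; compare \cite{BM, Sn}. We include a proof, based on the classical series for the invariant density. Let $\Lk$ be the transfer operator of $T_\beta$ on $L^1(J)$. Put $\phi_z=\mathbf 1_{[0,z]}$ for $z>0$ and $\phi_z=-\mathbf 1_{[z,0]}$ for $z<0$. Then $\Lk\phi_z=(\phi_{T_\beta z}-\phi_1)/T_\beta'(z)$. Hence the function $\Phi=\sum_{j\ge0}\phi_{y_j}/D_j$ satisfies
\[
\Lk\Phi=\Phi-\phi_1\sum_{j\ge0}D_j^{-1}.
\]
Since $\Lk$ preserves integrals, the last sum is zero and $\Lk\Phi=\Phi$. We have $y_0=1$ and $y_j\ne1$ for $j\ge1$. So $\Phi(y)\to1$ as $y\uparrow1$, and $\Phi$ is not zero in $L^1$. The positive and negative parts of $\Phi$ are again fixed by $\Lk$. By the uniqueness of $m_\beta$, the function $\Phi$ is a non-zero multiple of its density. Thus $\beta\gamma(\beta)=\int\Phi\ne0$.
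\end{proof}

We now keep the base fixed and let the point vary.

\begin{theorem}\label{t.fixed}
Let $\beta>1$ be any non-resonant real number. Then for $\nu$-almost every $x$, the fractional part of $x$ is normal in base $\beta$. In particular, this holds in the following two cases:
\begin{enumerate}
\item[(a)] $\nu$ is a non-atomic self-similar measure with positive weights and contraction ratios $r_i$, and $\log|r_i|/\log\beta\notin\Q$ for some $i$;
\item[(b)] $\nu$ is ergodic and of positive entropy for $x\mapsto bx\bmod1$, where $b\ge2$ is an integer, and $\log b/\log\beta\notin\Q$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $p\in\Z$. Take $\Kk=\{\beta\}$, $\Omega=\{\om:\lfloor g(\pi\om)\rfloor=p\}$, and $X(\om)=g(\pi\om)-p$. The points of $[0,1)$ with given first $\ell$ digits form an interval that is either empty or of positive length. There are finitely many such intervals, so (i) holds. If $\om,\om'\in\Omega$ have the same first $n$ digits, then
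\[
y_n(\om')-y_n(\om)=\beta^n\big(g(\pi\om')-g(\pi\om)\big).
\]
So (ii) holds with $c(\om)=|g'(\pi\om)|$, and Theorem~\ref{t.main} applies. Cases (a) and (b) follow from Propositions~\ref{p.res} and~\ref{p.dim}.
\end{proof}

\begin{remark}
Some independence assumption is necessary, since no point of the middle-thirds Cantor set is normal in base $3$.
\end{remark}

\section{Questions and Open Problems}\label{s.open}

We conclude with some problems that our results leave open.

\begin{enumerate}
\item We used that the slope of $T_\beta$ has constant modulus in order to show that the scaling factor is equidistributed. For a nonlinear map, this factor depends on the very orbit one is trying to understand. Does Theorem~\ref{t.tent} extend to the transversal piecewise expanding families of \cite{Sn}? Is there an analogue for the quadratic family?

\item We expect Theorems~\ref{t.one}, \ref{t.tent}, and~\ref{t.fixed} to hold for Gibbs measures on nonlinear dynamically defined Cantor sets, under a suitable non-resonance assumption in the last case. This would cover bases with bounded partial quotients.

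\item Our proof gives no rate. For a self-similar measure on the parameters, do the digit frequencies in the expansion of $1$ obey a central limit theorem?

\item Suppose that $\beta$ is resonant but is not a Pisot number. Which self-similar measures with contraction ratio $1/\beta$ give full measure to the numbers that are normal in base $\beta$?
\end{enumerate}

\appendix

\section{Resonant Bases and Positive Dimension}

We keep the notation of Section~\ref{s.main}. The measure $\pi\mu$ is called \emph{self-similar} if $\mu$ is a Bernoulli measure, whose weights $p_i$ we take to be positive. The facts below are standard.

\begin{prop}\label{p.res}
{\rm(a)} The set of resonant $\beta>1$ is countable.

{\rm(b)} If $\mu$ is a Bernoulli measure and $\log|r_i|/\log\beta\notin\Q$ for some $i$, then $\beta$ is non-resonant.

{\rm(c)} If all $|r_i|$ equal $r$ and $\log r/\log\beta\notin\Q$, then $\beta$ is non-resonant for every $\mu$.
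\end{prop}

\begin{proof}
For $\xi\in\R$, the operator $V_\xi u=\ee(\xi S_1)\,u\circ\sigma$ is an isometry of $L^2(\mu)$, and $V_\xi^k1=\ee(\xi S_k)$. By von Neumann's ergodic theorem, the averages of these functions tend to zero unless $V_\xi$ has a non-zero fixed vector $u$. In that case $(\om,t)\mapsto u(\om)\ee(-\xi t)$ is an eigenfunction, with frequency $-\xi$, of the suspension semiflow over $(\sigma,\mu)$ with roof function $S_1$. Eigenfunctions with different frequencies are orthogonal, so only countably many $\xi$ occur. This proves (a).

In case (b), let $\xi=q/\log\beta$ with $q\ne0$, and let $z=\sum_ip_i\,\ee(-\xi\log|r_i|)$. Then $|z|\le1$ and $z\ne1$. For $k\ge k'$ we have $\int\ee(\xi(S_k-S_{k'}))\,d\mu=z^{k-k'}$. So the averages in \eqref{e.nonres} tend to zero in $L^2$. In case (c) they are averages of a geometric progression whose ratio has modulus one and differs from $1$.
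\end{proof}

\begin{prop}\label{p.dim}
Condition \eqref{e.dim} holds for every non-atomic self-similar measure. Every ergodic $\times b$-invariant measure of positive entropy is of the form $\pi\mu$, with all $r_i=1/b$, and satisfies \eqref{e.dim}.
\end{prop}

\begin{proof}
Let $\pi\mu$ be self-similar and non-atomic. Then there are two words $u,v$ of the same length $q$ such that $\pi[u]$ and $\pi[v]$ are disjoint, and every sufficiently short interval misses one of these sets. Let $M(t)$ be the supremum of the measures of intervals of length $t$. By self-similarity, for small $t$,
\[
M(t)\le\big(1-\min_ip_i^q\big)\,M\big(t/\min_i|r_i|^q\big).
\]
Iterating gives $M(t)\le Ct^D$ for some $D>0$.

For the second statement, take $f_i(x)=(x+i)/b$, $0\le i<b$, and let $\mu$ be the law of the digit sequence. By the Shannon--McMillan--Breiman theorem, the local dimension along $b$-adic intervals is $h/\log b$ almost everywhere. The lower local dimension along $b$-adic intervals agrees almost everywhere with the one along centered intervals. So \eqref{e.dim} holds with $D=h/\log b$.
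\end{proof}

\end{document}
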